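\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}

\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\Draw}{\textsf{Draw}}
\newcommand{\Flip}{\textsf{Flip}}
\newcommand{\Refresh}{\textsf{Refresh}}
\newcommand{\Repair}{\textsf{Repair}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}\ }

\title{Optimal dynamic inference from coupling independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
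We study sampling-based inference in a Markov random field (MRF) whose graph and potentials change over time. Feng, He, Sun and Yin showed that, under the Dobrushin--Shlosman condition, $N$ approximate samples from an MRF with $n$ vertices and maximum degree $\Delta$ can be adapted to a change of total size $L$ in time $O(\Delta^2LN\log^3n+\Delta n)$.

We determine when the optimal update time is attainable on graphs of bounded degree. If the MRF satisfies coupling independence, then $N$ independent \emph{exact} samples can be updated in expected time $O(LN)$, plus the time to read the update. Conversely, coupling independence is necessary for such a bound on every class of MRFs closed under pinning. For the hardcore and Ising models we obtain the same bound throughout the uniqueness regime, with a constant independent of $\Delta$. For general MRFs of unbounded degree under the Dobrushin--Shlosman condition, we improve the earlier bound to $O(\Delta LN\log n+\Delta n)$.

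The main tool turns a recursion that contracts to first order into an unbiased estimator with constant expected cost. It also gives linear-time exact samplers, constant-time exact marginal samplers, and subquadratic approximate counting for the hardcore model at every subcritical fugacity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Markov random field (MRF) describes a distribution on $Q^V$ by potentials on the vertices and edges of a graph $G=(V,E)$. Marginal and posterior probabilities in such a model are usually estimated from independent samples. When the model changes, as it does in each step of a learning procedure, one would like to repair these samples at a cost proportional to the change.

Feng, He, Sun and Yin~\cite{FHSY} formulated this \emph{dynamic inference problem} for updates that may alter the graph and all potentials at once. Their algorithm stores a run of Gibbs sampling for each sample and edits it after every update. It needs the one-step coupling of the chain to contract, which the Dobrushin--Shlosman condition guarantees. This excludes part of the regime in which static sampling is easy. For instance, their algorithm handles the hardcore model at fugacity $\lambda<2/(\Delta-2)$, whereas the computational threshold is
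\[
\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}}\sim\frac{\e}{\Delta}
\]
\cite{Wei06,SS14}. The stored run also makes the samples approximate and costs logarithmic factors in time and space.

There is one evident obstruction to any dynamic sampler. If a small change of the model moves the Gibbs distribution far in transportation distance, then many spins must be rewritten. The absence of this obstruction is known as \emph{coupling independence}~\cite{CZ23}. It asserts that good couplings exist and gives no way of computing them. We show that on graphs of bounded degree it is the only obstruction.

\subsection{Our results}
Suppose that $N$ samples are maintained, and that an update lists $U$ changes of total size $L$. We prove the following.
\begin{itemize}
\item For MRFs of bounded degree with coupling independence, exact samples can be updated in the optimal expected time $O(LN+U)$. The algorithm stores only the instance and the samples. No lower bound on marginal probabilities is assumed.
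\item Coupling independence is necessary for this bound on classes closed under pinning, even if approximate samples and unlimited preprocessing are allowed.
\item For the hardcore model with $\lambda\le(1-\delta)\lambda_c(\Delta)$ and the Ising model with $(\Delta-1)\tanh|\beta|\le1-\delta$, the constant in $O(LN+U)$ depends only on $\delta$. The bound fails at $\delta=0$.
\item Under the hypotheses of~\cite{FHSY}, with arbitrary $\Delta$, approximate samples can be updated in time $O(\Delta LN\log n+\Delta n)$.
\end{itemize}
The Dobrushin--Shlosman condition implies coupling independence. So the first result strengthens the main theorem of~\cite{FHSY} for bounded degree, and the last one improves it for all degrees. The constant in the first result grows very quickly with $\Delta$, and we do not know whether it can be made polynomial.

\subsection{Related work}
Dynamic sampling was introduced by Feng, Vishnoi and Yin~\cite{FVY19}, whose exact sampler handles local updates when the interactions are weak. Feng, Guo and Yin~\cite{FGY22} gave an exact dynamic sampler when strong spatial mixing is faster than the growth of neighborhoods. This covers lattices, but on general graphs it is far more restrictive than uniqueness. Liu, Wang and Yin~\cite{LWY25} gave local and dynamic samplers for soft constraints, including the Ising model with $\e^{-2|\beta|}>1-1/(2\Delta)$, and a local sampler for colorings with $q\ge65\Delta$. A dynamic sampler in the local lemma regime appears in~\cite{LWYZZ26}. To our knowledge, no earlier dynamic sampler reaches the uniqueness threshold on general graphs.

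Exact marginal samplers with constant expected time go back to Anand and Jerrum~\cite{AJ22}; for the hardcore model theirs works when $\lambda<1/(\Delta-1)$. Chen, Chen, Liu and Zhang~\cite{CCLZ26} asked whether subquadratic counting is possible up to $\lambda_c(\Delta)$, and reduced this question to the existence of such a sampler. We supply the sampler.

The closest work in technique is that of Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ24}, who derived deterministic approximate counting from coupling independence and a marginal lower bound. We use their idea of recursing on a sphere with few disagreements. We also use the idea, due to Chen, Liu, Mani and Moitra~\cite{CLMM23}, of pinning a sphere one vertex at a time at the price of a harmonic sum. Shao and Shi~\cite{SS26} recently derived zero-freeness from coupling independence in several settings. These works do not give exact local or dynamic samplers.

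For two-spin systems we rely on Weitz's recursion~\cite{Wei06}, the square-root potential of~\cite{LLY13}, and the recursive coupling along self-avoiding walks (see~\cite{CF24}). Our basic operations on estimators come from the literature on Bernoulli factories~\cite{NP05,Hub16,GLR17}.

\subsection{Organization of the paper}
Section~\ref{sec:problem} defines the problem and Section~\ref{sec:results} states the results. Section~\ref{sec:prelim} contains preliminaries and Section~\ref{sec:outline} an outline. The dynamic sampler is presented in Section~\ref{sec:sampling} and analyzed in Section~\ref{sec:proofs}. Section~\ref{sec:inference} completes the proofs of the main results, and Section~\ref{sec:conclusion} concludes.

\section{Dynamic inference problem}\label{sec:problem}

\subsection{Markov random fields}
An instance $\I=(V,E,Q,\Phi)$ consists of a simple graph, a set $Q$ of $q$ spins, and potentials $\phi_v:Q\to\mathbb R\cup\{-\infty\}$ and $\phi_e:Q^2\to\mathbb R\cup\{-\infty\}$, the latter symmetric. Vertices and edges are called \emph{items} and are regarded as subsets of $V$. The Gibbs distribution is
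\[
\mu(\sigma)=\mu_\I(\sigma)\propto\exp\Big(\sum_{a\in V\cup E}\phi_a(\sigma_a)\Big),\qquad \sigma\in Q^V.
\]
Given spins $\sigma$ on the neighbors of $v$, the \emph{local field} of a spin $c$ at $v$ is $\phi_v(c)+\sum_{u\sim v}\phi_{uv}(\sigma_u,c)$. As in~\cite{FHSY}, we always assume that for every $v$ and $\sigma$ some spin has a finite local field.

A \emph{pinning} is any assignment $\tau\in Q^\Lambda$ with $\Lambda\subseteq V$, feasible or not. Vertices outside $\Lambda$ are \emph{free}. We write $\tau\sigma$ for the union of assignments on disjoint sets, and put
\[
Z^\tau=\sum_{\sigma\in Q^{V\setminus\Lambda}}\exp\Big(\sum_{a\not\subseteq\Lambda}\phi_a((\tau\sigma)_a)\Big).
\]
We have $Z^\tau>0$: start from any $\sigma$ and give each free vertex in turn a spin with finite local field. The normalized summands define a distribution $\mu^\tau$, whose marginal on $S$ is denoted by $\mu^\tau_S$. It is the Gibbs distribution of the instance $\I^\tau$ on the free vertices in which edges to $\Lambda$ are absorbed into vertex potentials. A class of instances is \emph{closed under pinning} if it contains $\I^\tau$ whenever it contains $\I$.

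The \emph{hardcore model} has $Q=\{0,1\}$ and gives an independent set $S$ the weight $\prod_{v\in S}\lambda_v$, where $\lambda_v\ge0$. The \emph{Ising model} has $Q=\{-1,+1\}$, edge potentials $\beta_e\sigma_u\sigma_v$, and arbitrary finite vertex potentials.

\subsection{Probabilistic inference and sampling}
An inference problem asks for a vector $\boldsymbol\theta(\I)\in\mathbb R^K$, such as a marginal or posterior distribution. Let $n=|V|$. An \emph{$(N,\epsilon)$-estimator} applies an estimating function $\mathcal E$ to $N(n)$ independent samples, each within total variation distance $\epsilon(n)$ of $\mu_\I$. The following notion is from~\cite{FHSY}.

\begin{definition}[\textbf{dynamical efficiency}]\label{def:efficient}
The triple $(N,\epsilon,\mathcal E)$ is \emph{dynamically efficient} if:
\begin{itemize}
\item $|N(n+1)-N(n)|=O(N(n)/n)$ and $|\epsilon(n+1)-\epsilon(n)|=O(\epsilon(n)/n)$;
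\item the value of $\mathcal E$ can be kept in $\widetilde O(nN(n)+K)$ bits, and can be updated in time $\widetilde O(\mathcal D+N(n))$ when $\mathcal D$ spins of the samples are changed, added or removed.
\end{itemize}
\end{definition}

Here $\widetilde O$ hides factors polylogarithmic in $n$. Constants in our bounds may depend on those in this definition.

\subsection{Dynamic inference problem}
An update replaces $\I$ by $\I'=(V',E',Q,\Phi')$, with $n'=|V'|$. It is given as a list of the $U$ items that are inserted, deleted or changed, together with their new potentials. As in~\cite{FHSY}, the updates do not depend on the random choices of the algorithm. The \emph{size} of an update is
\[
d(\I,\I')=|V\oplus V'|+|E\oplus E'|+\sum_{a\in(V\cap V')\cup(E\cap E')}\min\{1,\|\phi_a-\phi'_a\|_\infty\},
\]
where two entries equal to $-\infty$ have difference $0$. This is at most the distance used in~\cite{FHSY}. The task is to keep the samples explicitly, together with the estimator computed from them.

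A memory word may hold a real number. Arithmetic, $\exp$, $\log$, rounding and drawing a uniform real take unit time. Vertices, edges and neighborhoods are kept in arrays, and hash tables give the position of any item in these arrays in constant expected time. Space bounds do not count the instance itself.

\section{Main results}\label{sec:results}

A \emph{switch} is a pair $x=(\tau,\tau')$ of pinnings of the same set that differ at exactly one vertex, called its \emph{center}. For two distributions on configurations, $\W$ denotes the least expected Hamming distance over all couplings.

\begin{condition}[\textbf{coupling independence}~\cite{CZ23}]
An instance is \emph{$C$-coupling independent} if $\W(\mu^\tau,\mu^{\tau'})\le C$ for every switch $(\tau,\tau')$.
\end{condition}

\begin{condition}[\textbf{Dobrushin--Shlosman condition}]
Let $A(w,u)$ be the largest total variation distance between the conditional laws of $u$ given two assignments of its neighbors that differ only at $w$. The condition holds \emph{with gap $\delta$} if $\sum_uA(w,u)\le1-\delta$ for every $w$.
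\end{condition}

\begin{theorem}[\textbf{dynamic inference algorithm}]\label{thm:main}
Let $(N,\epsilon,\mathcal E)$ be dynamically efficient. Let $\I$ and $\I'$ have maximum degree at most $\Delta$, where $\Delta\ge3$, and let $d(\I,\I')\le L\le n/2$. In each setting below there is an algorithm that maintains $N(n)$ independent samples for the current instance and updates them from $\I$ to $\I'$ in expected time $T_{\mathsf{upd}}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Suppose that $\I'$ is $C$-coupling independent. Then the samples are exact, they are the only data stored, and
\[
T_{\mathsf{upd}}=O_{q,\Delta,C}\big(LN(n)+U\big).
\]
\item Suppose that $\I$ and $\I'$ are both hardcore models with all $\lambda_v\le(1-\delta)\lambda_c(\Delta)$, or both Ising models with all $(\Delta-1)\tanh|\beta_e|\le1-\delta$. Then the samples are exact, they are the only data stored, and
\[
T_{\mathsf{upd}}=O_\delta\big(LN(n)+U\big).
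\]
\item Suppose that $\I$ and $\I'$ satisfy the Dobrushin--Shlosman condition with gap $\delta$. Then each sample has error at most $\epsilon(n)$, the space is $O_{q,\delta}(nN(n)\log n)$ words, and
\[
T_{\mathsf{upd}}=O_{q,\delta}\big(\Delta LN(n)\log n+\Delta n\big).
\]
\end{enumerate}
In each setting an $(N,\epsilon)$-estimator of $\boldsymbol\theta$ is maintained with $\widetilde O(nN(n)+K)$ further bits, and is updated in expected time $\widetilde O(T_{\mathsf{upd}}+N(n))$.
\end{theorem}

The sampling time in (a) and (b) is optimal up to the constant, because the update must be read and inserting $L$ vertices creates $LN(n)$ spins. The hypotheses cannot be weakened either.

\begin{theorem}[\textbf{necessity}]\label{thm:converse}
Let $\mathfrak M$ be a class of instances of maximum degree at most $\Delta$ that is closed under pinning. Suppose that an algorithm, with any preprocessing and memory, keeps an explicit sample within total variation distance $1/n$ of the current Gibbs distribution. Suppose that it processes in expected time $T$ every update within $\mathfrak M$ that only changes at most $\Delta$ vertex potentials. Then every instance in $\mathfrak M$ is $(T+2)$-coupling independent.

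For the two classes in Theorem~\ref{thm:main}\textup{(b)} with $\delta=0$ and fixed $\Delta$, some such updates take expected time $\Omega(\log n)$.
\end{theorem}

Thus a class of bounded degree that is closed under pinning admits updates in time $O(LN+U)$ if and only if it is $C$-coupling independent for some $C$.

\para{Applications on specific models}
Table~\ref{tab} compares the resulting regimes with those of~\cite{FHSY}.

\begin{table}[h]
\small
\begin{tabular}{|c|c|c|c|}
\hline
model & regime in~\cite{FHSY} & regime here & degree \\ \hline
hardcore & $\lambda\le\frac{2-\delta}{\Delta-2}$ & $\lambda\le(1-\delta)\lambda_c(\Delta)$ & arbitrary\\ \hline
Ising & $\e^{-2|\beta|}\ge1-\frac{2-\delta}{\Delta+1}$ & $\e^{-2|\beta|}\ge1-\frac{2-\delta}{\Delta}$ & arbitrary\\ \hline
$q$-coloring & $q\ge(2+\delta)\Delta$ & $q\ge\frac{11}{6}\Delta$; \ $q\ge1.809\Delta$ if $\Delta\ge125$ & fixed\\ \hline
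$q$-coloring, large girth & $q\ge(2+\delta)\Delta$ & $q\ge\Delta+3$ & fixed\\ \hline
\end{tabular}
\medskip
\caption{Regimes with exact samples and update time $O(LN+U)$. In the last two rows $q$ is also fixed.}\label{tab}
\end{table}

The algorithm also has consequences for static instances.

\begin{corollary}\label{cor:static}
For an instance as in Theorem~\ref{thm:main}\textup{(a)} or \textup{(b)}, an exact sample from $\mu$ can be drawn in expected time $O(n)$, and an exact sample from any marginal $\mu_v$ in expected time $O(1)$. For fixed $\Delta$ and $\lambda<\lambda_c(\Delta)$ there is $x>0$ such that the hardcore partition function has a randomized approximation scheme with relative error $\varepsilon$ and expected time $\widetilde O(n^{2-x}\varepsilon^{-2(1-x)})$.
\end{corollary}

\section{Preliminaries}\label{sec:prelim}

\para{Pinnings}
Let $S$ be a set of free vertices and $\sigma\in Q^S$. Let $w^\tau(\sigma)$ be the product of $\e^{\phi_a}$ over the items $a\subseteq\Lambda\cup S$ that meet $S$. Then
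\begin{equation}\label{eq:marginal}
\mu^\tau_S(\sigma)=w^\tau(\sigma)\,Z^{\tau\sigma}/Z^\tau .
\end{equation}
For a switch $x=(\tau,\tau')$ we write $g_x=g(\tau,\tau')=\log(Z^{\tau'}/Z^\tau)$.

Distances are measured in the whole graph. The \emph{$r$-sphere} of $v$ is the set of free vertices at distance exactly $r$ from $v$; it has at most $\Delta^r$ elements. Once this sphere is pinned, the partition function factorizes into an inner and an outer part, and the spins inside and outside are independent. In that case $g_x$, for a switch centered at $v$, depends only on the ball of radius $r$. We call this fact \emph{separation}.

\para{Tilting}
We often change a distribution by the following rule.

\begin{lemma}\label{lem:tilt}
Let $\nu'\propto\alpha\nu$ with $0\le\alpha\le1$, and let $X\sim\nu$. Keep $X$ with probability $\alpha(X)$, and otherwise replace it by an independent sample from $\nu'$. The result has law $\nu'$.
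\end{lemma}
\begin{proof}
Its law is $\alpha\nu+(1-\E_\nu\alpha)\nu'$, and $\alpha\nu=(\E_\nu\alpha)\nu'$.
\end{proof}

To select each of $k$ objects independently with probability $p$, we jump between the selected ones with geometric random variables. This takes expected time $O(1+pk)$.

\para{Estimators}
A \emph{$B$-estimator} of a real number $z$ is a randomized procedure whose output lies in $[-B,B]$ and has mean exactly $z$. Different calls are independent, so sums, products and mixtures of estimators are estimators. A \emph{$p$-coin} shows heads with probability $p$; any estimator of $p$ with values in $[0,1]$ gives one.

We use the \emph{linear Bernoulli factory}~\cite{NP05,Hub16}. Given $D>1$, $\varepsilon>0$ and a $p$-coin with unknown $p\in[0,(1-\varepsilon)/D]$, it produces a $Dp$-coin in expected time and number of flips bounded in terms of $D$ and $\varepsilon$. Write $\varsigma(t)=1/(1+\e^{-t})$.

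\begin{lemma}\label{lem:ops}
Suppose that we have a $B$-estimator of $z$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item An $\e^{z-B}$-coin, and a $\varsigma(h+z)$-coin for any given $h\in[-\infty,\infty)$, can be produced with $O_B(1)$ expected calls.
\item If $B\le1/2$, $k\ge1$ and $|a_j|\le1$ for all $j$, then $\sum_{j\ge k}a_jz^j$ has a $2B^k$-estimator that makes $k+1$ expected calls.
\item If $|z|\le b/2$ for a given $b$, then $z$ has a $b$-estimator that makes $O_{B,b}(1)$ expected calls.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Multiply a Poisson$(2B)$ number of independent copies of $(\hat z+B)/(2B)$, where $\hat z$ is the output of the estimator. The product lies in $[0,1]$ and has mean $\e^{z-B}$. For the second coin, repeat the following round. With probability $1-\varsigma(h+B)$ stop with tails; otherwise flip the $\e^{z-B}$-coin and stop if it shows heads. The odds of heads are $\e^{h+z}$, and each round stops with probability at least $\e^{-2B}$.

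(ii) Choose $i\ge0$ with probability $2^{-i-1}$, and return $2^{i+1}a_{k+i}$ times a product of $k+i$ copies of $\hat z$.

(iii) We may assume $b<B$. Start with a $\frac{B+z}{2B}$-coin. The linear factory gives a $\frac{B+z}{B+b}$-coin, and hence a $\frac{b-z}{B+b}$-coin. A second application gives a $\frac{b-z}{2b}$-coin. Return $-b$ on heads and $b$ on tails.
\end{proof}

\section{Outline of the algorithm}\label{sec:outline}

Every update reduces to two local tasks: drawing one spin from its marginal, and repairing a sample after one pinned spin has changed. Coupling independence suggests how to do the second. Around the changed vertex there is a sphere of bounded radius on which the two distributions can be coupled with less than one expected disagreement. We couple the sphere and recurse on the disagreements. This recursion is subcritical.

The difficulty is that the law of the sphere depends on the whole graph. Its approximation to accuracy $\varepsilon$ by known methods costs $\varepsilon^{-k}$ with a large $k$. Refining approximations until a random choice is decided therefore does not give constant expected time.

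Instead we compute one approximation $\tilde g_x$ of each $g_x$, to a fixed small accuracy, and estimate the error $z_x=g_x-\tilde g_x$ without bias. The error satisfies an exact identity
\[
z_x=(\text{local term})+\sum_yc_{xy}z_y+(\text{terms of order two and higher in the }z_y).
\]
The coefficients $c_{xy}$ come from the coupling of the sphere, so $\sum_y|c_{xy}|$ is at most its expected number of disagreements. The linear part can thus be estimated by following at most one random $y$. The higher terms involve many $y$, but they are so small that they are rarely evaluated. Hence the estimator is a subcritical branching process too.

For the hardcore and Ising models the same scheme runs on Weitz's recursion. There the approximations are themselves estimated by sampling random neighbors, which removes the dependence on $\Delta$.

\section{Dynamic exact sampling}\label{sec:sampling}

\subsection{Two primitives}
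The algorithm is built from the following procedures.
\begin{itemize}
\item $\Draw(\tau,v)$ returns a fresh sample from $\mu^\tau_v$.
\item $\Flip(\tau,\tau';X)$, for a switch $(\tau,\tau')$ and $X\sim\mu^\tau$, modifies $X$ in place so that $X\sim\mu^{\tau'}$.
\end{itemize}
Pinnings are represented by marks on vertices and are never copied. Expected times for \Flip\ are taken over $X\sim\mu^\tau$. Two instances on the same graph are \emph{$\varepsilon$-close} if $\|\phi_a-\phi'_a\|_\infty\le\varepsilon$ for every item $a$.

\begin{proposition}\label{prop:CI}
For all $q,\Delta,C$ there is $\varepsilon_0\in(0,1/2)$ with the following property. On every instance that is $\varepsilon_0$-close to a $C$-coupling independent instance of maximum degree at most $\Delta$, both primitives can be implemented in expected time $O_{q,\Delta,C}(1)$.
\end{proposition}

\begin{proposition}\label{prop:two}
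For the models in Theorem~\ref{thm:main}\textup{(b)} and pinnings of at most two vertices, \Draw\ takes expected time $O_\delta(1)$. The procedure \Flip\ takes expected time $O_\delta(1)$ for the Ising model and $O_\delta(\Delta)$ for the hardcore model.
\end{proposition}

Both propositions are proved in Section~\ref{sec:proofs}. The primitives are combined in the procedure $\Refresh(D)$, which acts on a configuration $X\in Q^V$ and a set $D\subseteq V$. It repeats the following steps until $D$ is empty.
\begin{enumerate}
\item Pick $v\in D$ and let $c=\Draw(X_{D\setminus\{v\}},v)$.
\item If $c\ne X_v$, call \Flip\ on the switch that changes the pinning $X_D$ at $v$ to $c$.
\item Set $X_v=c$ and remove $v$ from $D$.
\end{enumerate}
Its hypothesis is the conditional Gibbs property of~\cite{FVY19}.

\begin{lemma}\label{lem:refresh}
Suppose that, given $X_D$, the rest of $X$ has law $\mu^{X_D}$. Then every call to \Flip\ in $\Refresh(D)$ receives a correctly distributed input. The output has law $\mu$ and is independent of the initial $X_D$.
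\end{lemma}
\begin{proof}
Condition on the initial $X_D$. After one round $X_v$ has law $\mu_v^{X_{D\setminus\{v\}}}$, and given $X_v$ the spins outside $D$ have the corresponding conditional law. So the hypothesis holds for $D\setminus\{v\}$, and we use induction.
\end{proof}

\subsection{Processing an update}\label{sec:update}
In this subsection the number $N$ of samples stays fixed. Different samples use independent randomness, so they remain independent.

\para{Changing one item}
Suppose that one edge is inserted or deleted, or one potential is changed, and call the item $a$. The law of the other spins given $X_a$ is the same before and after. By Lemma~\ref{lem:refresh}, running $\Refresh(a)$ in the new instance gives a sample from the new distribution that is independent of the old $X_a$.

If a potential changes by $\varepsilon_a=\|\phi_a-\phi'_a\|_\infty<1/2$, most samples need no work. The new distribution is the old one tilted by
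\[
\alpha=\exp(\phi'_a-\phi_a-\varepsilon_a)\in[1-2\varepsilon_a,1],
\]
where $\alpha=1$ on entries equal to $-\infty$. By Lemma~\ref{lem:tilt} it suffices to run $\Refresh(a)$ with probability $1-\alpha(X_a)$. We select each sample with probability $2\varepsilon_a$, and refresh a selected sample with probability $(1-\alpha(X_a))/(2\varepsilon_a)$. We call this a \emph{thinned refresh}. It handles $2\varepsilon_aN$ samples in expectation and has $O(1)$ further cost.

\para{Setting (a)}
The instances between $\I$ and $\I'$ need not be coupling independent, so we order the changes with care. Call a listed item \emph{minor} if it belongs to both instances and $\varepsilon_a\le\varepsilon_0$, and \emph{major} otherwise. There are at most $L/\varepsilon_0$ major items. Let $D$ be the set of vertices of $V'$ that lie in a major item. Let $\J$ be $\I'$ with the old potentials on the minor items.
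\begin{enumerate}
\item Install $\J$. In each sample, discard the spins of deleted vertices, give arbitrary spins to new vertices, and run $\Refresh(D)$.
\item For each minor item in turn, install its new potential and perform a thinned refresh.
\end{enumerate}
The items that meet $V'\setminus D$ are the same in $\I$ and $\J$ and have the same potentials. So Lemma~\ref{lem:refresh} applies in the first step, which yields samples from $\mu_\J$. The second step turns them into samples from $\mu_{\I'}$. Every instance used is $\varepsilon_0$-close to $\I'$. By Proposition~\ref{prop:CI} the expected time is $O(LN+U)$.

A new sample is generated in expected time $O(n')$ by running $\Refresh(V')$ on an arbitrary configuration.

\para{Setting (b)}
We process the items one at a time. We delete edges, delete the vertices (now isolated), change potentials, insert isolated vertices, and finally insert edges. All intermediate instances lie in the regime. An isolated vertex is sampled directly. A potential that changes by less than $1/2$ gets a thinned refresh. For every other item we refresh all samples.

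Each sample handled costs $O_\delta(1)$ in expectation. For the Ising model this is Proposition~\ref{prop:two}. For the hardcore model, \Flip\ is called only if an old or a newly drawn spin equals $1$. Samples are selected independently of their values, so this has probability $O(\lambda_c(\Delta))=O(1/\Delta)$. The total expected time is therefore $O_\delta(LN+U)$.

A new sample is generated in expected time $O_\delta(n')$ as follows. For the hardcore model, start with all fugacities equal to $0$, restore them one by one, and refresh each vertex. For the Ising model, start with all $\beta_e=0$ and restore them one by one. We have $|\beta_e|\le2/\Delta$, so each restoration is a tilt by a function $\alpha\ge1-4/\Delta$. Hence only the edges selected with probability $\min\{1,4/\Delta\}$ need be examined, and there are $O(n')$ of them in expectation. In both cases the position of an item in its array tells whether it has been restored.

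\subsection{Exact estimators from a contraction}
The next lemma is the core of both propositions.

\begin{lemma}\label{lem:core}
Let $M\ge1$ and $\eta=1/(12M^2)$. Let $(z_x)$ be real numbers indexed by a finite partially ordered set, and suppose that
\[
z_x=a_x+\sum_{y\prec x}c_{xy}z_y+r_x,\qquad \sum_{y\prec x}|c_{xy}|\le\frac1{12}.
\]
Suppose that for every $x$ we have:
\begin{enumerate}[label=\textup{(\roman*)}]
\item an $\eta/3$-estimator of $a_x$;
\item a procedure that returns each $y$, with the sign of $c_{xy}$, with probability $3|c_{xy}|$, and otherwise returns nothing;
\item an $M\eta^2$-estimator of $r_x$ that makes at most $M$ expected calls to arbitrary $\eta$-estimators of the $z_y$ with $y\prec x$.
\end{enumerate}
Then every $z_x$ has a recursive $\eta$-estimator. Each call runs each of \textup{(i)--(iii)} at most once, and the expected number of calls at recursion depth $j$ is at most $2^{-j}$.
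\end{lemma}
\begin{proof}
We use induction along the order. The output is a sum of three terms.
\begin{itemize}
\item The first is the output of (i).
\item If (ii) returns $y$, the second is $\operatorname{sgn}(c_{xy})\,\hat z_y/3$, where $\hat z_y$ comes from a recursive call. Otherwise it is $0$.
\item With probability $3M\eta$, the third is the output of (iii) divided by $3M\eta$. Otherwise it is $0$.
\end{itemize}
Each term is bounded by $\eta/3$, and their means add up to $z_x$. The expected number of direct recursive calls is at most $1/4+3M^2\eta=1/2$.
\end{proof}

\section{Proofs for dynamic sampling}\label{sec:proofs}

\subsection{Spatial mixing from coupling independence}
In this subsection $\I$ is $C$-coupling independent, with $C\ge1$, and has maximum degree at most $\Delta$. Put $R=\lceil24C\rceil$. By averaging over the radii, every switch has a radius $r\in\{1,\dots,R\}$ such that the $r$-sphere $S$ of its center satisfies
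\begin{equation}\label{eq:sphere}
\W(\mu^\tau_S,\mu^{\tau'}_S)\le1/24 .
\end{equation}

Let $\omega(t)$ be the least number such that every switch has a coupling with at most $\omega(t)$ expected disagreements at distance greater than $t$ from its center. The next bound is essentially from~\cite{CFGZZ24}.

\begin{lemma}\label{lem:decay}
We have $\omega(t)\le C\,2^{-\lfloor t/R\rfloor}$.
\end{lemma}
\begin{proof}
Clearly $\omega(t)\le C$. Couple the sphere in~\eqref{eq:sphere} optimally, obtaining $(\sigma,\sigma')$. By separation, it remains to couple the outside under $\tau\sigma$ and under $\tau\sigma'$. Change $\sigma$ into $\sigma'$ one vertex at a time. A vertex at distance more than $t+R$ from the center is at distance more than $t$ from $S$. The triangle inequality gives $\omega(t+R)\le\omega(t)/24$.
\end{proof}

We need to control $g_x$ under arbitrary boundary conditions, including very unlikely ones. The next lemma replaces the usual marginal lower bound. Fix $k\ge1$, depending only on $C$, such that $\omega(k-1)\le1/4$.

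\begin{lemma}\label{lem:harnack}
Let $x$ be a switch centered at $v$. Changing the spin of one pinned vertex $u$ at distance $2k$ from $v$ changes $g_x$ by at most $\log4$.
\end{lemma}
\begin{proof}
There are four pinnings, indexed by $i\in\{0,1\}$ for the spin at $v$ and $j\in\{0,1\}$ for the spin at $u$. Let $Z_{ij}$ be their partition functions and $p_{ij}$ their marginals on the $k$-sphere of $v$. Separate the items that contain a vertex at distance less than $k$ from $v$ from the other items. This shows that $Z_{ij}\,p_{ij}(\sigma)$ is a function of $(i,\sigma)$ times a function of $(j,\sigma)$. Hence
\[
\sqrt{Z_{00}Z_{11}}\sum_\sigma\sqrt{p_{00}(\sigma)p_{11}(\sigma)}=\sqrt{Z_{01}Z_{10}}\sum_\sigma\sqrt{p_{01}(\sigma)p_{10}(\sigma)} .
\]
The sphere is at distance at least $k$ from both $u$ and $v$. So any two of the $p_{ij}$ are within total variation distance $2\omega(k-1)\le1/2$, and both sums lie in $[1/2,1]$. Therefore $Z_{00}Z_{11}/(Z_{01}Z_{10})\in[1/4,4]$.
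\end{proof}

\begin{lemma}[\textbf{spatial mixing}]\label{lem:ssm}
For every $\gamma>0$ and all $\ell\ge\ell_0(C,\Delta,\gamma)$ the following holds. For every switch $(\tau,\tau')$ and every assignment $\xi$ of the $\ell$-sphere of its center,
\[
|g(\tau\xi,\tau'\xi)-g(\tau,\tau')|\le\gamma .
\]
\end{lemma}
\begin{proof}
Let $v$ be the center and let $\ell>2k$. We pin the sphere to $\xi$ one vertex at a time, in an order chosen below. Let $(\rho,\rho')$ be the current switch and $P$ the part of the sphere that is still free.

Fix $u\in P$. For a pinning $\pi$ that leaves $u$ free, put $\kappa(\pi)=Z^{\pi(u,\xi_u)}/Z^\pi$, where $(u,c)$ is the assignment of $c$ to $u$. Pinning $u$ changes $g(\rho,\rho')$ by $\log(\kappa(\rho')/\kappa(\rho))$.

Let $T_u$ be the $2k$-sphere of $u$ under $\rho$. No vertex of $T_u$ is adjacent to $u$. So, for $\zeta\in Q^{T_u}$, equation~\eqref{eq:marginal} gives
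\[
\kappa(\rho)=\sum_\zeta\mu^\rho_{T_u}(\zeta)\,\kappa(\rho\zeta),
\qquad
\frac1{\kappa(\rho\zeta)}=\sum_{c\in Q}w^\rho(u,c)\,\frac{Z^{\rho\zeta(u,c)}}{Z^{\rho\zeta(u,\xi_u)}} ,
\]
and likewise for $\rho'$. By Lemma~\ref{lem:harnack} and the second identity, the numbers $\kappa(\rho\zeta)$ are within a factor $H=4^{\Delta^{2k}}$ of each other. By separation $\kappa(\rho\zeta)=\kappa(\rho'\zeta)$, since $v$ is at distance more than $2k$ from $u$. The first identity now gives
\[
\Big|\log\frac{\kappa(\rho')}{\kappa(\rho)}\Big|\le H\,\dtv(\mu^\rho_{T_u},\mu^{\rho'}_{T_u}).
\]

Every vertex lies in at most $\Delta^{2k}$ of the sets $T_u$, and these sets are at distance at least $\ell-2k$ from $v$. So the right-hand sides, summed over $u\in P$, are at most
\[
\varepsilon_\ell=H\Delta^{2k}\,\omega(\ell-2k-1).
\]
We pin next a vertex that changes $g$ by at most $\varepsilon_\ell/|P|$. The total change is at most $\varepsilon_\ell\,(1+\ell\log\Delta)$. By Lemma~\ref{lem:decay} this tends to $0$ as $\ell\to\infty$, uniformly in the instance.
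\end{proof}

\subsection{The primitives under coupling independence}
We prove Proposition~\ref{prop:CI}. Keep $R$ as above and put
\[
m=\Delta^R,\qquad M=20m^2,\qquad \eta=\frac1{12M^2},\qquad \gamma=\frac{\eta}{12m}.
\]
Take $\ell>R$ for which Lemma~\ref{lem:ssm} holds with error $\gamma/4$. Take $\varepsilon_0$ so small that $\varepsilon_0$ times the number of items in any ball of radius $\ell$ is at most $\gamma/8$. Let $\J$ be $\varepsilon_0$-close to the $C$-coupling independent instance $\I$. Quantities refer to $\J$ unless they are marked with $\I$. We call a quantity \emph{local} if it can be computed in time $O_{q,\Delta,C}(1)$.

\para{Local approximations}
For a switch $x=(\tau,\tau')$, let $\tilde g_x=g(\tau\xi_0,\tau'\xi_0)$, where $\xi_0$ gives one fixed spin to the whole $\ell$-sphere of the center. By separation this is local.

For every assignment $\xi$ of that sphere, closeness gives $|g(\tau\xi,\tau'\xi)-g^\I(\tau\xi,\tau'\xi)|\le\gamma/4$. Thus $g(\tau\xi,\tau'\xi)$ is within $\gamma/2$ of $g_x^\I$. Since $w^\tau(\xi)=w^{\tau'}(\xi)$, equation~\eqref{eq:marginal} shows that $\e^{g_x}$ is an average of the numbers $\e^{g(\tau\xi,\tau'\xi)}$. With $z_x=g_x-\tilde g_x$ we obtain
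\begin{equation}\label{eq:approx}
|g_x-g^\I_x|\le\gamma/2,\qquad|\tilde g_x-g_x^\I|\le\gamma/2,\qquad|z_x|\le\gamma .
\end{equation}

\para{An approximate coupling of a sphere}
Fix $x=(\tau,\tau')$ and a radius $r\in\{1,\dots,R\}$. Let $S$ be the $r$-sphere of the center, so $|S|\le m$. For $\sigma,\sigma'\in Q^S$, let $P(\sigma,\sigma')$ be the sequence of switches that leads from $\tau\sigma$ to $\tau\sigma'$ by changing the disagreeing vertices in a fixed order. These switches have more pinned vertices than $x$, and this is the order $\prec$ used in Lemma~\ref{lem:core}. Fix $\sigma_0\in Q^S$ and define
\[
\tilde F(\sigma)=\sum_{y\in P(\sigma_0,\sigma)}\tilde g_y,\qquad
\psi(\sigma)=\sum_{y\in P(\sigma_0,\sigma)}z_y .
\]
Then $Z^{\tau\sigma}=Z^{\tau\sigma_0}\e^{\tilde F(\sigma)+\psi(\sigma)}$ and $|\psi|\le m\gamma$. Define two distributions on $Q^S$ by
\[
\nu(\sigma)=\frac1{\tilde Z}\,w^\tau(\sigma)\,\e^{\tilde F(\sigma)},\qquad
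\nu'(\sigma)=\frac1{\tilde Z'}\,w^{\tau'}(\sigma)\,\e^{g(\tau\sigma,\tau'\sigma)+\tilde F(\sigma)} .
\]
They and their normalizing constants are local, since $g(\tau\sigma,\tau'\sigma)$ is local by separation. By~\eqref{eq:marginal},
\begin{equation}\label{eq:exact}
\mu^\tau_S\propto\nu\,\e^{\psi},\qquad\mu_S^{\tau'}\propto\nu'\e^\psi,\qquad
g_x=\log\frac{\tilde Z'}{\tilde Z}+\log\E_{\nu'}\e^\psi-\log\E_\nu\e^\psi .
\end{equation}

Replacing $w$, $g$ and $\tilde g$ in the definitions of $\nu$ and $\nu'$ by $w^\I$, $g^\I$ and $g^\I$ gives the two marginals on $S$ in $\I$. By~\eqref{eq:approx} this changes each unnormalized weight by a factor within $\e^{\pm2m\gamma}$. So it moves each distribution by at most $4m\gamma$ in total variation. For the radius supplied by~\eqref{eq:sphere} for $\I$, we get
\[
\W(\nu,\nu')\le\frac1{24}+8m^2\gamma\le\frac1{12}.
\]
The algorithm finds a radius with $\W(\nu,\nu')\le1/12$, and an optimal coupling $\pi$ of $\nu$ and $\nu'$, by solving $R$ linear programs of constant size. We fix this radius from now on. If $S$ is empty, all sums over switches below are empty.

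\para{Estimating $z_x$}
Let $\mathcal R(\nu)=\log\E_\nu\e^\psi-\E_\nu\psi$, which lies in $[0,2m\gamma]$. For any $\sigma,\sigma'$,
\[
\psi(\sigma')-\psi(\sigma)=\sum_{y\in P(\sigma,\sigma')}z_y+\Big(\sum_{y\in P(\sigma,\sigma')}\tilde g_y-\tilde F(\sigma')+\tilde F(\sigma)\Big),
\]
and the bracket is local. Average this over $\pi$ and substitute in~\eqref{eq:exact}. The result is
\begin{equation}\label{eq:identity}
z_x=a_x+\sum_yc_{xy}z_y+r_x,\qquad c_{xy}=\Pr_{(\sigma,\sigma')\sim\pi}[y\in P(\sigma,\sigma')],\qquad r_x=\mathcal R(\nu')-\mathcal R(\nu),
\end{equation}
where $a_x$ is local. The $c_{xy}$ are local and sum to $\W(\nu,\nu')\le1/12$. The identity itself gives $|a_x|\le\gamma+\gamma/12+2m\gamma\le\eta/3$. So we have (i) and (ii) of Lemma~\ref{lem:core}.

For (iii), put $b=m\eta\le1/4$. Each $\psi(\sigma)$ has a $b$-estimator that makes at most $m$ calls. Put $Y=\E_\nu\e^\psi-1$, so that
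\[
\mathcal R(\nu)=\big(\log(1+Y)-Y\big)+\big(Y-\E_\nu\psi\big).
\]
Drawing $\sigma\sim\nu$ and applying Lemma~\ref{lem:ops}(ii) to the exponential series gives a $2b$-estimator of $Y$ and a $2b^2$-estimator of $Y-\E_\nu\psi$. They make $2$ and $3$ expected calls to estimators of $\psi$. Applying the same lemma to $Y$ gives an $8b^2$-estimator of $\log(1+Y)-Y$, with $6$ such calls. We treat $\nu'$ in the same way. Thus $r_x$ has a $20m^2\eta^2$-estimator that makes at most $18m\le M$ expected calls.

By Lemma~\ref{lem:core}, every $z_x$ has an $\eta$-estimator with constant expected time.

\para{The procedure \Draw}
Fix a spin $c_0$ and let $x(c)$ be the switch from $\tau(v,c_0)$ to $\tau(v,c)$. For $c=c_0$ set $\tilde g_{x(c)}=z_{x(c)}=0$. By~\eqref{eq:marginal},
\[
\mu^\tau_v(c)\propto w^\tau(v,c)\,\e^{\tilde g_{x(c)}}\,\e^{z_{x(c)}} .
\]
Propose $c$ in proportion to the first two factors, and accept it with an $\e^{z_{x(c)}-\eta}$-coin from Lemma~\ref{lem:ops}(i). Repeat until a proposal is accepted. Each round succeeds with probability at least $\e^{-2\eta}$.

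\para{The procedure \Flip}
Let $\sigma=X_S$, which has law $\mu^\tau_S$. We produce $\sigma'\sim\mu_S^{\tau'}$ from $\sigma$ in three moves.
\begin{enumerate}
\item Pass from $\mu^\tau_S$ to $\nu$ by Lemma~\ref{lem:tilt} with $\alpha=\e^{-\psi-b}$.
\item Pass from $\nu$ to $\nu'$ with the coupling $\pi$.
\item Pass from $\nu'$ to $\mu_S^{\tau'}$ by Lemma~\ref{lem:tilt} with $\alpha=\e^{\psi-b}$. A fresh sample from $\mu_S^{\tau'}$, if needed, is obtained by at most $m$ successive calls to \Draw.
\end{enumerate}
The coins come from Lemma~\ref{lem:ops}(i). The first and third moves each discard their input with probability at most $2b$. So $\sigma$ and $\sigma'$ differ in at most $1/12+4bm\le1/2$ places in expectation.

Given $(\sigma,\sigma')$, the spins outside $S$ still have law $\mu^{\tau\sigma}$. We call \Flip\ recursively on the switches of $P(\sigma,\sigma')$, in order. By induction on the number of free vertices, each call receives a correctly distributed input, and afterwards these spins have law $\mu^{\tau\sigma'}$. Finally we set $X_S=\sigma'$ and redraw the free spins at distance less than $r$ from their law under $\tau'\sigma'$, by enumeration. By separation, $X$ now has law $\mu^{\tau'}$.

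A call does constant expected work of its own and makes at most $1/2$ recursive calls in expectation. This proves Proposition~\ref{prop:CI}.\qed

\subsection{The primitives for the hardcore and Ising models}\label{sec:two}
We prove Proposition~\ref{prop:two}. Identify the Ising spins $-1,+1$ with $0,1$, and put $\lambda=(1-\delta)\lambda_c(\Delta)$. For $\Delta\ge3$ we have $\lambda_c(\Delta)\le4$, $\Delta\lambda_c(\Delta)\le12$ and $|\beta_e|\le2/\Delta$.

\para{Weitz's recursion}
We now allow a pinned vertex to show $1$ to an initial segment of its neighbor array and $0$ to its other neighbors. The definitions of $Z^\tau$ and $\mu^\tau$ are unchanged. Let $|\tau|$ be the number of pinned vertices.

A \emph{node} is a pair $x=(\tau,v)$ with $v$ free. Let $u_1,\dots,u_d$ be the neighbors of $v$. Let $\tau_i$ extend $\tau$ by making $v$ show $1$ exactly to $u_1,\dots,u_i$. Put $g_x=\log(Z^{\tau_d}/Z^{\tau_0})$. Then
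\[
\mu^\tau_v(1)=\varsigma(h_x+g_x),
\]
where $h_x\in[-\infty,\infty)$ is the log-odds due to $\phi_v$ and the pinned neighbors. It can be computed in time $O(1+|\tau|)$.

The \emph{children} of $x$ are the nodes $y=(\tau_{i-1},u_i)$ with $u_i$ free. A node that is a child has at most $\Delta-1$ children. Telescoping over $i$ and summing over the spin of $u_i$ gives
\[
g_x=\sum_{y\text{ child of }x}f_y(g_y),
\]
where, with $\beta=\beta_{vu_i}$,
\[
f_y(t)=-\log(1+\e^{h_y+t})\quad\text{(hardcore)},\qquad
f_y(t)=\log\frac{1+\e^{h_y+t+4\beta}}{1+\e^{h_y+t}}-2\beta\quad\text{(Ising)}.
\]
In the hardcore model $\e^{h_y}\le\lambda$. In the Ising model $|f_y|\le2|\beta|$ and $|f'_y|\le\tanh|\beta|$. In both models
\begin{equation}\label{eq:influence}
|f'_y(g_y)|=|\mu^{\tau_i}_{u_i}(1)-\mu^{\tau_{i-1}}_{u_i}(1)| .
\end{equation}
The recursion preserves the interval $\mathcal K$, defined as $[-12,0]$ for the hardcore model and $[-12,12]$ for the Ising model. In particular all $g_x$ lie in $\mathcal K$.

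The following contraction is known~\cite{Wei06,LLY13}. We include a proof, since we need it uniformly in $\Delta$ and in the fugacities.

\begin{lemma}\label{lem:contract}
Fix a node $x$ and $k\ge1$. Give arbitrary values $t_y\in\mathcal K$ to its descendants at depth $k$, and define $t_y$ at smaller depths by the recursion. Let $c_y$ be the product of $f'_{y'}(t_{y'})$ over the nodes $y'\ne x$ on the path from $x$ to $y$. Then
\[
\sum_{y\text{ at depth }k}|c_y|\le\kappa_k:=12\,\e^6(1-\delta/10)^{k-1}.
\]
\end{lemma}
\begin{proof}
The sum at depth $1$ is at most $12$. In the Ising model each further level multiplies the sum by at most $1-\delta$.

For the hardcore model put $W(t)=\varsigma(t+\log\lambda)^{-1/2}$, which varies by a factor at most $\e^6$ on $\mathcal K$. Let $y\ne x$ have depth less than $k$ and children $y_i$. Put $p_i=|f'_{y_i}(t_{y_i})|$. Then $p_i\le W(t_{y_i})^{-2}$ and $\e^{t_y}=\prod_i(1-p_i)$.

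Let $D=\Delta-1$, $p=\frac1D\sum_ip_i$ and $s=\lambda_c(\Delta)(1-p)^D\le4$. The function $(1-p)^D(D^2p-1)$ has its maximum on $[0,1]$ at $p=1/D$, where it equals $1/\lambda_c(\Delta)$. Hence $D^2ps\le1+s$. By the Cauchy--Schwarz and arithmetic--geometric mean inequalities,
\[
\Big(\sum_i\frac{p_iW(t_{y_i})}{W(t_y)}\Big)^2\le D^2p\,\frac{(1-\delta)s}{1+(1-\delta)s}\le\frac{(1-\delta)(1+s)}{1+(1-\delta)s}\le1-\frac\delta5 .
\]
So each further level multiplies $\sum_y|c_y|W(t_y)$ by at most $1-\delta/10$.
\end{proof}

Define the truncations $g_x^{(0)}=0$ and $g_x^{(j)}=\sum_yf_y(g_y^{(j-1)})$. The mean value theorem and Lemma~\ref{lem:contract} give
\begin{equation}\label{eq:trunc}
|g_x-g_x^{(j)}|\le12\kappa_j\qquad(j\ge1).
\end{equation}

\para{Estimating the truncations}
We claim that a $B$-estimator of $t$ yields $O_B(1)$-estimators of $\Delta f_y(t)$, $\Delta f'_y(t)$ and $\Delta f_y''(t)$, with $O_B(1)$ expected calls. Indeed, let $\xi$ be uniform in $[0,1]$. For the Ising model,
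\[
f_y(t)=4\beta\,\E\,\varsigma(h_y+t+4\beta\xi)-2\beta,\qquad\varsigma'=\varsigma(1-\varsigma),\qquad\varsigma''=\varsigma(1-\varsigma)(1-2\varsigma).
\]
For the hardcore model,
\[
f_y(t)=-\e^{h_y}\e^t\,\E[1-\varsigma(h_y+t+\log\xi)],\qquad
f_y^{(j)}(t)=-\e^{h_y}\e^t\,(1-\varsigma(h_y+t))^j\quad(j=1,2).
\]
Both $\Delta|\beta|$ and $\Delta\e^{h_y}$ are bounded, so the claim follows from Lemma~\ref{lem:ops}(i). The resulting estimator of $\Delta f_y'(t)$ has a fixed, known sign.

To estimate a sum over children, choose an index uniformly from $\{1,\dots,\Delta\}$. If it names a child, estimate $\Delta$ times that term; otherwise return $0$. Together with Lemma~\ref{lem:ops}(iii), induction on $j$ shows that $g_x^{(j)}$ has a $24$-estimator with expected time $O_j(1+|\tau|)$.

\para{Estimating $g_x$}
Fix $k$ with $\kappa_k\le1/12$. Below we choose $M$, and thus $\eta$, in terms of $k$ alone. We then choose $\ell$ with $24\kappa_\ell\le\eta/6$, and put $z_x=g_x-g_x^{(\ell)}$.

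For a descendant $y$ of $x$ at depth $j\in\{0,\dots,k\}$, put $t_y=g_y^{(\ell+k-j)}$ and $e_y=g_y-t_y$. The values $t_y$ satisfy the recursion. Define $c_y$ as in Lemma~\ref{lem:contract}, with $c_x=1$, and write $\bar y$ for the parent of $y$. Apply Taylor's formula at each of the $k$ levels. Since $e_y=z_y$ at depth $k$, we get
\[
z_x=\underbrace{t_x-g_x^{(\ell)}}_{a_x}+\sum_{y\text{ at depth }k}c_yz_y+\underbrace{\sum_{j=1}^k\ \sum_{y\text{ at depth }j}c_{\bar y}\,e_y^2\int_0^1(1-\xi)f_y''(t_y+\xi e_y)\,d\xi}_{r_x}.
\]
We check the three hypotheses of Lemma~\ref{lem:core}.

(i) By~\eqref{eq:trunc} we have $|t_y-g_y^{(\ell)}|\le\eta/6$ for all $y$ at depths $0,\dots,k$. By Lemma~\ref{lem:ops}(iii) these differences have $\eta/3$-estimators. This includes $a_x$.

(ii) Choose $k$ uniform indices to reach a random descendant $y$ at depth $k$, if there is one. Multiply the estimators of $\Delta|f'|$ along the path and normalize. This gives a trial that returns each $y$ with probability $|c_y|/M_0$, for some $M_0=O_k(1)$ with $M_0\ge1$. Put $\Gamma=\sum_y|c_y|\le1/12$. The linear factory turns the success of this trial into a $3\Gamma$-coin. On heads, repeat the trial until it succeeds and return its outcome. Each $y$ is returned with probability $3|c_y|$, and the expected number of repetitions is at most $3M_0$.

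(iii) The number $e_y=z_y-(t_y-g_y^{(\ell)})$ has a $2\eta$-estimator that makes one recursive call. Hence $t_y+\xi e_y$ has a $25$-estimator. For each $j$, choose $y$ by $j$ uniform indices and choose $\xi$ uniformly. Multiply $1-\xi$ by estimators of $\Delta^{j-1}c_{\bar y}$ and $\Delta f''_y(t_y+\xi e_y)$, and by two estimators of $e_y$. Summing over $j$ gives an $M\eta^2$-estimator of $r_x$ with at most $M$ expected recursive calls. Here $M$ depends only on $k$, because all bounds on the ranges of these estimators are independent of $\ell$.

So Lemma~\ref{lem:core} applies. A call at recursion depth $j$ has at most $|\tau|+jk$ pinned vertices. The total expected time is therefore $\sum_j2^{-j}O_\delta(1+|\tau|+jk)=O_\delta(1+|\tau|)$. Adding the estimator of $g_x^{(\ell)}$ gives a $25$-estimator of $g_x$. By Lemma~\ref{lem:ops}(i) we obtain a $\varsigma(h_x+g_x)$-coin, which is \Draw.

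\para{The procedure \Flip}
To change $v$ from $0$ to $1$ at the node $x=(\tau,v)$, pass through $\tau_0,\tau_1,\dots,\tau_d$. To change it from $1$ to $0$, pass through them in reverse. The step between $\tau_{i-1}$ and $\tau_i$ does nothing if $u_i$ is pinned. Otherwise it alters the marginal of $u_i$ and leaves the law of the other spins given $X_{u_i}$ unchanged. We move $X_{u_i}$ to its new marginal as follows.
\begin{itemize}
\item In the hardcore model, set $X_{u_i}=0$ if $v$ now shows $1$ to $u_i$. Otherwise $X_{u_i}$ was $0$, and we replace it using \Draw.
\item In the Ising model, use Lemma~\ref{lem:tilt} and \Draw. Here $\alpha$ equals $1$ on the spin that gains probability and $\e^{-4|\beta|}\ge1-8/\Delta$ on the other. So only the neighbors selected with probability $\min\{1,8/\Delta\}$ need be examined.
\end{itemize}
If $X_{u_i}$ changes, we call \Flip\ at the child $(\tau_{i-1},u_i)$. That call receives a correctly distributed input, and correctness follows by induction on the number of free vertices.

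In each case $X_{u_i}$ can move in only one direction. So it changes with the probability in~\eqref{eq:influence}. By Lemma~\ref{lem:contract} with $t_y=g_y$, the expected number of calls at depth $j\ge1$ is at most $\kappa_j$. Such a call does $O_\delta(1+|\tau|+j)$ expected work in the Ising model, and $\Delta$ times as much in the hardcore model. Since $\sum_jj\kappa_j=O_\delta(1)$, Proposition~\ref{prop:two} follows.\qed

\subsection{The Dobrushin--Shlosman condition with unbounded degree}\label{sec:DS}
We now describe the sampler for setting (c), again with $N$ fixed. Following~\cite{FHSY}, we store a run of Gibbs sampling and edit it along a coupling. The factor $\Delta$ is saved by a constant-time filter that avoids most evaluations of conditional laws. Constants here depend on $q$ and $\delta$.

\para{The stored run}
For each sample we store $T$ sweeps of Gibbs sampling. Each sweep visits the vertices in their order of insertion. The \emph{record} $(t,u)$ holds the spin given to $u$ in sweep $t$, and $(0,u)$ holds a fixed spin. The \emph{inputs} of a record with $t\ge1$ are the latest earlier records of the neighbors of $u$. A record is an input of at most one record of each neighbor, and we call these records its \emph{children}. The sample consists of the spins in sweep $T$.

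Each record also caches its $q$ local fields. For each field it stores the exact number of terms equal to $-\infty$, and the sum of the other terms up to an additive error of at most $1$. When one input changes, the cache is adjusted in constant time and its error stays the same.

\para{Repairing a run}
Suppose that the spin of a record $r$ of the vertex $w$ has changed from $a$ to $b$. The procedure $\Repair(r)$ visits the children of $r$ one at a time. For a child $r'$ of the vertex $u$, it changes the value shown to $r'$ from $a$ to $b$. This changes the conditional law of $r'$ from $p$ to $p'$. The spin of $r'$ is moved by an optimal coupling of $p$ and $p'$, and $\Repair(r')$ is called if the spin changes.

Fix all records up to $r$ and the values that they currently show to later records. Suppose that the later records have the law of the chain given these values. We claim that \Repair\ preserves this property. This follows by backward induction on $r$: at the child $r'$, condition on all earlier records; the coupling gives $r'$ its new law, and the recursive call corrects the records after it. The same induction shows that every call receives a correctly distributed input. A call makes at most $\sum_uA(w,u)\le1-\delta$ direct recursive calls in expectation. So the expected number of calls at depth $j$ is at most $(1-\delta)^j$.

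Computing $p$ and $p'$ takes time $O(\Delta)$, which we cannot afford for every child. If $r'$ has spin $c$, the coupling changes it with probability $(1-p'(c)/p(c))_+$. This is at most
\[
\chi(c)=\sum_{c':\,p'(c')>0}p'(c')\Big(1-\frac{p'(c)\,p(c')}{p(c)\,p'(c')}\Big)_+ .
\]
The fraction equals $\exp(\phi_{wu}(b,c)+\phi_{wu}(a,c')-\phi_{wu}(a,c)-\phi_{wu}(b,c'))$, and the cache gives $p'$ within a factor $\e^2$. So in constant time we can compute $\hat\chi$ with $\chi(c)\le\hat\chi\le\e^4\chi(c)$. With probability $\min\{1,\hat\chi\}$ we compute $p$ and $p'$ exactly, and change the spin with the appropriate conditional probability. Otherwise we keep the spin. Now
\[
\E_{c\sim p}\,\chi(c)=\dtv(p\otimes p',\,p'\otimes p)\le2\,\dtv(p,p')\le2A(w,u).
\]
So a call performs $O(1)$ exact computations in expectation. Thus \Repair, including its recursion, takes expected time $O(\Delta)$.

\para{The number of sweeps}
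A child lies at most one sweep after its parent. So a change of one initial spin reaches sweep $T$ with probability at most $(1-\delta)^T/\delta$. Comparing with a stationary start, the sample has error at most $\epsilon(n)$ once
\[
T\ge T_0(n)=\frac1\delta\log\frac{n}{\delta\,\epsilon(n)} .
\]
Definition~\ref{def:efficient} gives $T_0(n)=O(\log n)$ and $|T_0(n)-T_0(n')|=O(L/n)$. We take $T=\lceil T_0(n)+\xi\rceil$, where $\xi$ is uniform in $[0,1]$ and is drawn once for each sample. The expected number of sweeps to add or remove is then $|T_0(n)-T_0(n')|$. A sweep costs $O(\Delta n)$, so this costs $O(\Delta L)$ per sample. We do it at the end of the update.

\para{Processing an update}
For $u\in V'$, put $\varepsilon_u=1$ if $u$ is new or lies in an edge of $E\oplus E'$. Otherwise put $\varepsilon_u=\min\{1,\sum_{a\ni u}\|\phi_a-\phi_a'\|_\infty\}$. Then $\sum_u\varepsilon_u\le2L$.

We go through the records of $V'$ in time order and convert each from the transition rule of $\I$ to that of $\I'$. Deleted vertices keep the rule of $\I$, and their records are discarded at the end. If $\varepsilon_u=1$, we draw the record afresh. If $\varepsilon_u<1$, its new law is its old law tilted by a function with values in $[\e^{-2\varepsilon_u},1]$, and we use Lemma~\ref{lem:tilt}. Whenever the spin of an old record changes, we call \Repair. All later records still follow the rule of $\I$, so the analysis above applies. At the end we have a run of the chain for $\I'$.

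Only the records selected with probability $\min\{1,2\varepsilon_u\}$ need be examined. We select them vertex by vertex, over all sweeps and samples, and bucket them by sweep. There are $O(LN\log n)$ of them in expectation, and each costs $O(\Delta)$ in expectation.

It remains to restore the caches. If $\varepsilon_u<1$, the new potentials add at most $\varepsilon_u$ to the errors at $u$ and do not affect the infinite terms. Each vertex has a counter that starts uniformly in $[0,1)$ and increases by $\varepsilon_u$ at each update. When its integer part changes, we recompute all caches of $u$ in time $O(\Delta N\log n)$. This happens with probability $\varepsilon_u$, and it keeps all errors at most $1$.

Editing the instance and computing the $\varepsilon_u$ takes time $O(\Delta n)$. The total expected time is $O(\Delta LN\log n+\Delta n)$. A new sample, with its run, is generated in time $O(\Delta n\log n)$.

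\section{Proofs for dynamic inference}\label{sec:inference}

\subsection{Proof of the main theorem}
Sections~\ref{sec:update} and~\ref{sec:DS} prove the stated bounds when the number of samples does not change. Since $|n-n'|\le L\le n/2$, Definition~\ref{def:efficient} gives $|N(n')-N(n)|=O(LN(n)/n)$. We discard or generate that many samples. Each costs $O(n)$ in settings (a) and (b), and $O(\Delta n\log n)$ in setting (c). This stays within $T_{\mathsf{upd}}$.

We record every write to the samples. The number $\mathcal D$ of changed spins is at most the running time. By Definition~\ref{def:efficient}, the estimator is updated in expected time $\widetilde O(T_{\mathsf{upd}}+N(n))$. This proves Theorem~\ref{thm:main}.\qed

\subsection{Proof of necessity}
Let $(\tau,\tau')$ be a switch of $\I\in\mathfrak M$. The instances $\I^\tau$ and $\I^{\tau'}$ belong to $\mathfrak M$ and differ in at most $\Delta$ vertex potentials. Run the algorithm on the first and update it to the second. Its two samples differ in at most $T$ places in expectation. The law of each sample is within $\W$-distance $1$ of its target, because its total variation error is at most the reciprocal of the number of vertices. Hence $\W(\mu^\tau,\mu^{\tau'})\le T+2$.

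For the second claim, let $D=\Delta-1$ and take the complete $D$-ary tree of height $h$. For the Ising model use zero vertex potentials and $\tanh\beta=1/D$. For the hardcore model give the leaves fugacity $1/(D-1)\le\lambda_c(\Delta)$ and all other vertices fugacity $\lambda_c(\Delta)$. Then every vertex with an unoccupied parent is occupied with probability $1/D$.

In both models, switching the root changes the marginal of each vertex at depth $j$ by exactly $D^{-j}$. Summing over the vertices gives $\W(\mu^\tau,\mu^{\tau'})\ge h=\Omega(\log n)$. The argument above then gives $T\ge h-2$. This proves Theorem~\ref{thm:converse}.\qed

\subsection{Dynamic inference on specific models}
We first recall why the Dobrushin--Shlosman condition implies $(1/\delta)$-coupling independence. Take an optimal coupling for a switch centered at $v$. Let $d_u$ be the probability of disagreement at $u$, with $d_v=1$. Resampling a free vertex $u$ in both copies, with an optimal coupling of the conditional laws, gives another coupling. By optimality, $d_u\le\sum_wA(w,u)\,d_w$. Summing over the free vertices gives $\W\le(1-\delta)(1+\W)$, so $\W\le1/\delta$.

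The first two rows of Table~\ref{tab} are Theorem~\ref{thm:main}(b), after a change of $\delta$ for the Ising model. The last two rows follow from Theorem~\ref{thm:main}(a) and known results. For fixed $q$ and $\Delta\ge3$, uniform proper colorings are $O(1)$-coupling independent, under all pinnings, in each of these cases:
\begin{itemize}
\item $q\ge\frac{11}6\Delta$, or $\Delta\ge125$ and $q\ge1.809\Delta$~\cite{CFGZZ24};
\item $q\ge\Delta+3$ and the girth is at least a constant depending on $\Delta$~\cite{CLMM23,CFGZZ24}.
\end{itemize}
In the same way, Theorem~\ref{thm:main}(a) applies to antiferromagnetic two-spin systems of bounded degree in the uniqueness regime, whose coupling independence is proved in~\cite{CF24}.

\begin{proof}[Proof of Corollary~\ref{cor:static}]
Global samples were generated in Section~\ref{sec:update}, and marginal samples are given by \Draw.

The procedure \Flip\ of Section~\ref{sec:two} is a coupling with at most $\sum_j\kappa_j$ expected disagreements, under every pinning. So the subcritical hardcore model is coupling independent. Proposition~\ref{prop:CI} then gives an exact marginal sampler, under arbitrary pinnings, on all graphs of maximum degree $\Delta$. It takes constant expected time, needs no preprocessing, and reads the graph only through adjacency lists. By~\cite[Theorem~1.4]{CCLZ26}, such a sampler for a fixed $\lambda<\lambda_c(\Delta)$ yields an approximation scheme with expected time $\widetilde O(n^{2-x}\varepsilon^{-2(1-x)})$ for some $x=x(\Delta,\lambda)>0$.
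\end{proof}

\section{Conclusion}\label{sec:conclusion}

For classes of bounded degree that are closed under pinning, samples can be repaired at a cost proportional to the change of the model exactly when coupling independence holds. In that case the samples can be kept exact, and no history needs to be stored. For the hardcore and Ising models this holds throughout the uniqueness regime, uniformly in the degree.

The dependence on the degree for general MRFs remains open. Our constant under coupling independence comes from enumeration over large balls, and it is natural to ask for a bound of the form $\Delta^{O_{q,C}(1)}$. Under the Dobrushin--Shlosman condition our bound is linear in $\Delta$, but for unbounded degree it still has a factor $\log n$ and the samples are approximate.

\begin{thebibliography}{LWY+26}

\bibitem[AJ22]{AJ22}
K.~Anand and M.~Jerrum.
Perfect sampling in infinite spin systems via strong spatial mixing.
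\emph{SIAM J. Comput.}, 51(4), 2022.

\bibitem[CCLZ26]{CCLZ26}
X.~Chen, Z.~Chen, K.~Liu, and X.~Zhang.
Subquadratic counting via perfect marginal sampling.
arXiv:2604.02235, 2026.

\bibitem[CF24]{CF24}
X.~Chen and W.~Feng.
Rapid mixing via coupling independence for spin systems with unbounded degree.
arXiv:2407.04672, 2024.

\bibitem[CFG+24]{CFGZZ24}
X.~Chen, W.~Feng, H.~Guo, X.~Zhang, and Z.~Zou.
Deterministic counting from coupling independence.
arXiv:2410.23225, 2024.

\bibitem[CLMM23]{CLMM23}
Z.~Chen, K.~Liu, N.~Mani, and A.~Moitra.
Strong spatial mixing for colorings on trees and its algorithmic applications.
In \emph{FOCS}, 2023.

\bibitem[CZ23]{CZ23}
X.~Chen and X.~Zhang.
A near-linear time sampler for the Ising model with external field.
In \emph{SODA}, 2023.

\bibitem[FGY22]{FGY22}
W.~Feng, H.~Guo, and Y.~Yin.
Perfect sampling from spatial mixing.
\emph{Random Structures \& Algorithms}, 61(4), 2022.

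\bibitem[FHSY21]{FHSY}
W.~Feng, K.~He, X.~Sun, and Y.~Yin.
Dynamic inference in probabilistic graphical models.
In \emph{ITCS}, 2021. arXiv:1904.11807.

\bibitem[FVY19]{FVY19}
W.~Feng, N.~K. Vishnoi, and Y.~Yin.
Dynamic sampling from graphical models.
In \emph{STOC}, 2019.

\bibitem[GLR17]{GLR17}
F.~B. Gon\c{c}alves, K.~{\L}atuszy\'nski, and G.~O. Roberts.
Barker's algorithm for Bayesian inference with intractable likelihoods.
\emph{Braz. J. Probab. Stat.}, 31(4), 2017.

\bibitem[Hub16]{Hub16}
M.~Huber.
Nearly optimal Bernoulli factories for linear functions.
\emph{Combin. Probab. Comput.}, 25(4), 2016.

\bibitem[LLY13]{LLY13}
L.~Li, P.~Lu, and Y.~Yin.
Correlation decay up to uniqueness in spin systems.
In \emph{SODA}, 2013.

\bibitem[LWY25]{LWY25}
H.~Liu, C.~Wang, and Y.~Yin.
Local Gibbs sampling beyond local uniformity.
arXiv:2502.10795, 2025.

\bibitem[LWY+26]{LWYZZ26}
H.~Liu, C.~Wang, Y.~Yin, Y.~Zhang, and C.~Zhou.
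A counting and sampling Lov\'asz local lemma.
arXiv:2608.08616, 2026.

\bibitem[NP05]{NP05}
\c{S}.~Nacu and Y.~Peres.
Fast simulation of new coins from old.
\emph{Ann. Appl. Probab.}, 15(1A), 2005.

\bibitem[SS14]{SS14}
A.~Sly and N.~Sun.
Counting in two-spin models on $d$-regular graphs.
\emph{Ann. Probab.}, 42(6), 2014.

\bibitem[SS26]{SS26}
S.~Shao and K.~Shi.
Coupling independence implies zero-freeness.
arXiv:2610.12456, 2026.

\bibitem[Wei06]{Wei06}
D.~Weitz.
Counting independent sets up to the tree threshold.
In \emph{STOC}, 2006.

\end{thebibliography}

\end{document}
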